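\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\clspa}{\overline{\operatorname{span}}\,}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\oo}{^{\circ\circ}}

\begin{document}
\title[Banach spaces of the form $X^{**}/X$]{Almost disjoint families
and the Banach spaces of the form $X^{**}/X$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B10, 46B26; Secondary 03E15, 46B03}

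\begin{abstract}
Lindenstrauss proved that every separable Banach space is isomorphic
to $X^{**}/X$ for some Banach space~$X$ (\emph{Israel
J.~Math.}~1971), and Davis, Figiel, Johnson, and Pe{\l}czy\'nski
extended this to weakly compactly generated spaces. We show in ZFC
that it does not extend to all Banach spaces. More precisely, the
closed subspace of~$\ell_\infty$ generated by~$c_0$ and the indicator
functions of an almost disjoint family is isomorphic to a space of the
form $X^{**}/X$ if and only if it is a Borel subset of~$\R^\N$. We
also obtain a Banach space of density~$\aleph_1$ none of whose
non-separable subspaces has this form.
\end{abstract}
\maketitle

\section{Introduction and statement of the main result}
\noindent
In 1950, James~\cite{james1} discovered a Banach space which has
codimension one in its bidual. This raises the problem of which Banach
spaces occur, up to isomorphism, as the quotient $X^{**}/X$ of a
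bidual by the canonical image of the original space. Building on later
work of James~\cite{james2}, Lindenstrauss~\cite{lin} showed that all
separable spaces do, and his result was soon generalized as
follows~\cite{dfjp}.

\begin{theorem}[Davis, Figiel, Johnson, and Pe{\l}czy\'nski]\label{dfjpThm}
Every weakly compactly generated Banach space is isomorphic to
$X^{**}/X$ for some Banach space~$X$.
\end{theorem}

Bellenot's $J$-sums~\cite{bellenot} provide a general framework for
constructions of this kind. Since $(X^{**}/X)^*\cong X^{***}/X^*$, the
class of spaces that occur is closed under duality, so it
contains~$\ell_1(\Gamma)$ and~$\ell_\infty(\Gamma)$ for every
set~$\Gamma$. These results leave open whether \emph{every} Banach
space occurs. As far as we know, no counterexample has been found,
even under additional set-theoretic assumptions.

We shall answer this question in the negative by determining exactly
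which members of a classical family of spaces occur. An \emph{almost
disjoint family} is a non-empty collection~$\A$ of infinite subsets
of~$\N$, any two of which have finite intersection. Following Johnson
and Lindenstrauss~\cite{JL}, we associate with it the Banach space
\[ Z_\A = \clspa\bigl(c_0\cup\{1_a : a\in\A\}\bigr)\subseteq\ell_\infty, \]
where $1_a$ is the indicator function of~$a$. We give~$\R^\N$ the
product topology, and identify the power set of~$\N$ with
$\{0,1\}^\N$.

\begin{theorem}\label{mainThm}
The following conditions on an almost disjoint family~$\A$ are
equivalent:
\begin{enumerate}
\item[\textup{(a)}] $Z_\A$ is isomorphic to $X^{**}/X$ for some Banach
space~$X;$
\item[\textup{(b)}] $Z_\A$ is isomorphic to $X^{**}/X$ for some Banach
space~$X$ with separable dual;
\item[\textup{(c)}] $Z_\A$ is a Borel subset of~$\R^\N;$
\item[\textup{(d)}] $\A$ can be turned into a Borel subset of
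$\{0,1\}^\N$ by altering each of its members in finitely many places.
\end{enumerate}
\end{theorem}

No infinite, maximal almost disjoint family is Borel, by a theorem of
Mathias~\cite{mathias}, so each such family gives a counterexample.
Our proof also shows that Lindenstrauss's theorem fails hereditarily
at the first uncountable density.

\begin{corollary}\label{mainCor}
There is a closed subspace of~$\ell_\infty$ of density~$\aleph_1$ in
which no non-separable space of the form $X^{**}/X$ embeds
isomorphically.
\end{corollary}

Theorem~\ref{mainThm} complements Theorem~\ref{dfjpThm} in two further
respects:
\begin{itemize}
\item being of the form $X^{**}/X$ is not a three-space property,
because~$c_0$ and $Z_\A/c_0\cong c_0(\A)$ are always weakly compactly
generated;
\item the implication (d)$\Rightarrow$(b) realizes spaces which cannot
be reached from Theorem~\ref{dfjpThm} and duality, because for
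uncountable~$\A$, the space~$Z_\A$ is neither weakly compactly
generated nor isomorphic to a dual space.
\end{itemize}

Our starting point is Laustsen and Skillicorn's computation~\cite{LS}
of $E_{\text{R}}^{**}/E_{\text{R}}$ for Read's
space~$E_{\text{R}}$~\cite{read}. It takes place in a direct sum~$Y$
of James-like spaces. Each summand contributes one new vector~$\Phi$
to the bidual, the weak$^*$-limit of its summing
vectors~$\sigma_m$, so that $\xi\mapsto(\xi_t\Phi)_t$ places a
sequence space inside $Y^{**}/Y$. What becomes of this sequence space
on passing to a quotient $Y/N$ is then read off from the subspace
$Y+N\oo$ of~$Y^{**}$.

To prove that (d) implies~(b), we place~$Z_\A$ inside $Y^{**}/Y$ in
the same way, except that we use the tails $\Phi-\sigma_m$ instead
of~$\Phi$. They agree with~$\Phi$ modulo the James space, but are
weak$^*$-small, and this allows the indices~$m$ to encode a
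parametrization of the Borel set~$\A$. We then isolate the copy
of~$Z_\A$ by the interpolation method of~\cite{dfjp}.

In the opposite direction, the main difficulty is that~(a) puts no
restriction on~$X$. By studying $X+N\oo$ as~$N$ ranges over the
separable subspaces of~$X$, we shall show that~$X$ may be replaced
with a subspace that has separable dual. The model for this step is
Valdivia's theorem~\cite{valdivia} that~$X$ is the direct sum of a
separable and a reflexive space whenever $X^{**}/X$ is separable.
After this reduction, descriptive set theory applies. For earlier work
on the descriptive complexity of almost disjoint families and their
function spaces, see~\cite{MP}.

\section{Subspaces of $X^{**}/X$ and the proof of
Theorem~{\normalfont\ref{mainThm}}}
\noindent
We first fix our notation and list the results that we shall quote.
Two propositions follow, one for each direction of
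Theorem~\ref{mainThm}, and we then deduce the theorem and its
corollary.

Scalars are real; the complex case is covered by the note at the end.
We write~$B_X$ for the closed unit ball of a Banach space~$X$,
$\pi_X\colon X^{**}\to X^{**}/X$ for the quotient mapping, and~$\cc$
for the cardinality of the continuum. The bidual of a closed
subspace~$N$ of~$X$ is identified with the bipolar
$N\oo\subseteq X^{**}$, so that $X\cap N\oo=N$. The following facts
are standard.
\begin{enumerate}
\item[(F1)] $\pi_X[N\oo]$ is closed and isomorphic to $N^{**}/N$.
Indeed, for $u\in N\oo$ and $x\in X$, we have
$\dist(x,N)=\dist(x,N\oo)\le\|x-u\|$, and hence
$\dist(u,N)\le2\dist(u,X)$.
\item[(F2)] $X/N$ is reflexive if and only if $X^{**}=X+N\oo$, because
the bidual of the quotient mapping $X\to X/N$ is surjective with
kernel~$N\oo$.
\item[(F3)] $X^{***}$ is the direct sum of~$X^*$ and the annihilator
of~$X$, and the latter is isometric to $(X^{**}/X)^*$.
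\end{enumerate}

Let $L$ be a weak$^*$-compact subset of a bidual~$Y^{**}$. Each signed
measure $\mu\in C(L)^*$ has a \emph{barycentre} $r(\mu)\in Y^{**}$,
given by $\langle g,r(\mu)\rangle=\int_L\langle g,u\rangle\,d\mu(u)$
for $g\in Y^*$. The operator~$r$ is an adjoint, and it maps the unit
ball of~$C(L)^*$ onto the weak$^*$-closed absolutely convex hull
of~$L$. If~$\mu$ is concentrated on a weak$^*$-compact, convex
set~$C$, then $r(\mu)\in\spa C$.

For an almost disjoint family~$\A$, the formula
$(qz)(a)=\lim_{t\in a}z_t$ defines a surjective operator
$q\colon Z_\A\to c_0(\A)$ such that
\begin{equation}\label{eqq}
\|qz\|=\dist(z,c_0)\qquad(z\in Z_\A),
\end{equation}
as one checks on the dense subspace $c_0+\spa\{1_a:a\in\A\}$. Since
$\ell_1$ and $\ell_1(\A)$ have cardinality~$\cc$, so does~$Z_\A^*$.
Therefore
\begin{equation}\label{eqcard}
|Z^*|\le\cc\quad\text{for every closed subspace $Z$ of $Z_\A$.}
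\end{equation}

We shall quote the following theorems.
\begin{enumerate}
\item[(T1)] (Odell and Rosenthal~\cite{OR}.) If a separable Banach
space~$F$ contains no isomorphic copy of~$\ell_1$, then every element
of~$F^{**}$ is the weak$^*$-limit of a sequence in~$F$.
\item[(T2)] (Argyros, Dodos, and Kanellopoulos~\cite{ADK}.) If~$N$ is a
separable Banach space with non-separable dual, then~$N^{**}$ contains
an unconditional family of unit vectors of cardinality~$|N^{**}|$.
\item[(T3)] (Burgess~\cite{burgess}.) Let a Polish group act
continuously on a Polish space, and let~$P$ be an invariant Borel set.
If the orbits in~$P$ are the non-empty fibres of a Borel mapping
$P\to\R^\N$, then some Borel subset of~$P$ meets each of these orbits
in exactly one point.
\item[(T4)] (See \cite[Theorems 13.1, 13.7, 15.1, 18.10, and
29.1]{kechris}.) A Borel subset of a Polish space carries a finer
Polish topology with the same Borel sets, and it is the image of a
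closed subset of~$\N^\N$ under a continuous bijection. Its image under
an injective Borel mapping into a Polish space is Borel. A Borel
subset of a product of two Polish spaces whose vertical sections are
countable has Borel projection onto the first factor. Every
uncountable analytic set contains a copy of the Cantor set.
\end{enumerate}

Our first proposition says that a subspace of $Y^{**}/Y$ can be
realized if it is generated by a weak$^*$-compact, convex set. The
second half of its proof is the interpolation construction
of~\cite{dfjp}, whose behaviour modulo the original spaces was studied
by Gonz\'alez~\cite{gonzalez}; we verify directly what we need.

\begin{proposition}\label{propReal}
Let $Y$ be a Banach space with separable dual, and let~$K$ be a
non-empty, weak$^*$-compact, absolutely convex subset of~$Y^{**}$.
Then $Z=\clspa\pi_Y[K]$ is isomorphic to $X^{**}/X$ for some Banach
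space~$X$ with separable dual.
\end{proposition}

\begin{proof}
We first construct a bounded, absolutely convex set $W\subseteq Y$
whose weak$^*$-closure $\widetilde W$ in~$Y^{**}$ satisfies
\begin{equation}\label{eqW}
B_Z\subseteq\overline{\pi_Y[\widetilde W]}\subseteq Z.
\end{equation}
Take dense sequences $(g_i)$ in~$B_{Y^*}$ and $(y_i)$ in~$Y$. The norm
$p(u)=\sum_i2^{-i}|\langle g_i,u\rangle|$ induces the weak$^*$-topology
on each bounded subset of~$Y^{**}$. Enumerate the weak$^*$-compact sets
\[ (mK-y_i)\cap B_{Y^{**}}\qquad(m,i\in\N) \]
as $(C_j)_{j\in\N}$. The union of the sets~$\pi_Y[C_j]$ contains every
element of $\spa\pi_Y[K]$ of norm less than one, so it is dense
in~$B_Z$.

By Goldstine's theorem and compactness, there are finite sets
$G_j\subseteq B_Y$ such that each point of~$B_{Y^{**}}$ has
$p$-distance at most~$1/j$ from~$G_j$. Set
\[ D_j=\{u-y: u\in C_j,\ y\in G_j,\ p(u-y)\le1/j\}
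\qquad\text{and}\qquad D=\{0\}\cup\bigcup_{j\in\N}D_j. \]
Each~$D_j$ is a weak$^*$-compact subset of~$2B_{Y^{**}}$ with
$\pi_Y[D_j]=\pi_Y[C_j]$. As $p\le1/j$ on~$D_j$, the set~$D$ is
weak$^*$-compact too. Using Goldstine's theorem again, choose finite
sets $F_n\subseteq2B_Y$ whose Hausdorff distance from~$D$ with respect
to~$p$ is at most~$1/n$. Then $L=D\cup\bigcup_nF_n$ is the
weak$^*$-closure of $\bigcup_nF_n$. Let~$W$ be the absolutely convex
hull of $\bigcup_nF_n$. Since $D\subseteq\widetilde W$, the first
inclusion in~\eqref{eqW} holds.

For the second, write a given element of~$\widetilde W$ as~$r(\mu)$,
where $\mu\in C(L)^*$. Countably many sets of the form $mK+y$, where
$m\in\N$ and $y\in Y$, cover~$L$. Hence $\mu=\sum_k\mu_k$, where
$\sum_k\|\mu_k\|<\infty$ and each~$\mu_k$ is concentrated on one of
these weak$^*$-compact, convex sets. Then $r(\mu_k)\in Y+\spa K$, and
$r(\mu)=\sum_kr(\mu_k)$ in norm, so that $\pi_Yr(\mu)\in Z$. This
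proves~\eqref{eqW}.

Now let~$Y_n$ denote~$Y$ with the equivalent norm given by the
Minkowski functional of $2^nW+2^{-n}B_Y$. The unit ball of~$Y_n^{**}$
is $2^n\widetilde W+2^{-n}B_{Y^{**}}$. Let~$X$ be the closed subspace
of $\bigl(\bigoplus_{n\in\N}Y_n\bigr)_{\ell_2}$ consisting of the
constant sequences. Then~$X^*$ is separable, being a quotient of
$\bigl(\bigoplus_nY_n^*\bigr)_{\ell_2}$. The functionals
$(x_k)\mapsto\langle x_n-x_1,g\rangle$, where $n\in\N$ and $g\in Y^*$,
annihilate~$X$, so
$X^{**}=X\oo\subseteq\bigl(\bigoplus_nY_n^{**}\bigr)_{\ell_2}$ also
consists of constant sequences. We may therefore define an operator
\[ U\colon\ (u,u,\ldots)\mapsto\pi_Yu,\quad X^{**}\to Y^{**}/Y, \]
and $\ker U=X$.

If $(u,u,\ldots)\in B_{X^{**}}$, then
$u\in2^n\widetilde W+2^{-n}B_{Y^{**}}$, so that
$\dist(\pi_Yu,Z)\le2^{-n}$ for each~$n$. Thus~$U$ maps into~$Z$. On
the other hand, $(w,w,\ldots)\in B_X$ for $w\in W$, and so by
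weak$^*$-compactness $(u,u,\ldots)\in B_{X^{**}}$ for
$u\in\widetilde W$. By~\eqref{eqW}, the closure of $U[B_{X^{**}}]$
contains~$B_Z$, which implies that $U[X^{**}]=Z$, as in the proof of
the Open Mapping Theorem. Hence $X^{**}/X\cong Z$.
\end{proof}

The second proposition contains the obstruction.

\begin{proposition}\label{propBorel}
Let $\A$ be an almost disjoint family, and let~$Z$ be a closed
subspace of~$Z_\A$ which is isomorphic to $X^{**}/X$ for some Banach
space~$X$. Then:
\begin{enumerate}
\item[\textup{(i)}] every separable subspace of~$X$ has separable dual;
\item[\textup{(ii)}] $X/E$ is reflexive for some closed, separable
subspace~$E$ of~$X;$
\item[\textup{(iii)}] $Z$ is a Borel subset of~$\R^\N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a surjective operator $\Theta\colon X^{**}\to Z$ with kernel~$X$
and norm at most one, and write $\Theta u=(\phi_t(u))_{t\in\N}$. The
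functionals~$\phi_t$ belong to~$B_{X^{***}}$, and their common kernel
is~$X$. Let~$\mathscr S$ be the collection of closed, separable
subspaces of~$X$. For $N\in\mathscr S$, the subspace
$Z(N)=\Theta[N\oo]$ of~$Z$ is closed and isomorphic to $N^{**}/N$
by~(F1). Since $|N^*|\le\cc$, (F3) and~\eqref{eqcard} give
\begin{equation}\label{eqthird}
|N^{***}|\le\cc\qquad(N\in\mathscr S).
\end{equation}

(i). Assume that $N\in\mathscr S$ has non-separable dual. By~(T2),
$N^{**}$ contains an unconditional family $(u_\gamma)_{\gamma<\cc}$ of
unit vectors. The functionals~$\phi_t$, together with a sequence
in~$N^*$ which separates the points of~$N$, separate the points
of~$N^{**}$. As~$\cc$ has uncountable cofinality, there are
$\psi\in N^{***}$ and $\varepsilon>0$ such that
$|\psi(u_\gamma)|\ge\varepsilon$ for~$\cc$ many~$\gamma$. By
unconditionality, these~$u_\gamma$ are equivalent to the unit vector
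basis of~$\ell_1(\cc)$. Hence $\ell_\infty(\cc)$ is a quotient
of~$N^{***}$, contrary to~\eqref{eqthird}.

(ii). Consider the subspace $Z_0=\bigcup_{N\in\mathscr S}Z(N)$ of~$Z$.
Every countable subset of~$Z_0$, and hence every separable subset, is
contained in a single~$Z(N)$. Let $(c_i)$ be a dense sequence
in~$c_0$. We can then choose $N\in\mathscr S$ such that
$\dist(c_i,Z(N))=\dist(c_i,Z_0)$ for each~$i$. For $z\in Z_0$, we have
\[ \dist(z,Z(N))\le\|z-c_i\|+\dist(c_i,Z_0)\le2\|z-c_i\|\qquad(i\in\N), \]
so that, by~\eqref{eqq},
\begin{equation}\label{eqdist}
\dist(z,Z(N))\le2\|qz\|\qquad(z\in Z_0).
\end{equation}

By~(i), there is a countable set $G\subseteq B_{X^*}$ whose
restrictions to~$N$ are norm-dense in~$B_{N^*}$. Restriction to~$N\oo$
is a weak$^*$-continuous mapping $X^{***}\to N^{***}$, so by
Goldstine's theorem, it maps the weak$^*$-closure of~$G$ in~$X^{***}$
onto~$B_{N^{***}}$. For each $t\in\N$, take~$\chi_t$ in this closure
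such that $\chi_t=\phi_t$ on~$N\oo$, and set $g_t=\chi_t|_X\in X^*$.
Then~$g_t$ vanishes on~$N$, and therefore on~$N\oo$ when regarded as
an element of~$X^{***}$. It follows that $\phi_t-\chi_t+g_t$ vanishes
on $X+N\oo$, and it has norm at most~$3$. By the Open Mapping Theorem,
there are a constant~$C$ and functionals $\eta_t\in Z^*$ such that
\begin{equation}\label{eqeta}
\eta_t\circ\Theta=\phi_t-\chi_t+g_t,\qquad\eta_t|_{Z(N)}=0,
\qquad\text{and}\qquad\|\eta_t\|\le C\qquad(t\in\N).
\end{equation}

We claim that the subspace
\[ H=\{z\in Z_0 : z_t=\eta_t(z)\ \text{for each}\ t\in\N\} \]
is separable. By \eqref{eqdist} and~\eqref{eqeta}, we have
$|\eta_t(z)|\le2C\|qz\|$ for $z\in Z_0$, so the Hahn--Banach Theorem
provides $\kappa_t\in\ell_1(\A)$ of norm at most~$2C$ such that
$\eta_t(z)=\langle qz,\kappa_t\rangle$ for $z\in Z_0$. The
union~$\A_0$ of the supports of the~$\kappa_t$ is countable, and
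\[ \|z\|=\sup_{t\in\N}|\eta_t(z)|\le2C\,\bigl\|(qz)|_{\A_0}\bigr\|
\qquad(z\in H). \]
Thus~$H$ embeds isomorphically in $c_0(\A_0)$, and the claim follows.

The subspace $S=\clspa(G\cup\{g_t:t\in\N\})$ of~$X^*$ is also
separable. Hence we can choose $E\in\mathscr S$ so large that
$H\subseteq Z(E)$ and the restriction mapping $S\to E^*$ is an
isometry. The adjoint $E\oo\to S^*$ of this isometry is surjective.

Let $F\in\mathscr S$ contain~$E$, and let $u\in F\oo$. Take
$v\in E\oo$ such that $u-v$ annihilates~$S$. Then $g_t(u-v)=0$, and
also $\chi_t(u-v)=0$ because~$\chi_t$ lies in the weak$^*$-closure
of~$G$. By~\eqref{eqeta}, the element $\Theta(u-v)$ of
$Z(F)\subseteq Z_0$ therefore belongs to~$H$, and so to~$Z(E)$. Hence
$\Theta u\in Z(E)$, which means that $u=x+w$ for some $x\in X$ and
$w\in E\oo$. Here $x=u-w\in X\cap F\oo=F$. We conclude that
$F^{**}=F+E\oo$, so $F/E$ is reflexive by~(F2). Every separable
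subspace of~$X/E$ is contained in a space~$F/E$ of this kind, and
so~$X/E$ is reflexive by the Eberlein--\v{S}mulian Theorem.

(iii). By~(ii) and~(F2), $\Theta$ maps~$E^{**}=E\oo$ onto~$Z$, and the
kernel of this restriction is~$E$. The space~$E^*$ is separable
by~(i). It contains no copy of~$\ell_1$ by~\eqref{eqthird}, because
$|\ell_1^{**}|=2^\cc$. Hence~(T1) shows that each $\phi_t|_{E^{**}}$
is the pointwise limit of a sequence of weak$^*$-continuous
functionals.

Let $(f_i)$ be a dense sequence in~$B_{E^*}$, and define a linear
injection $\iota\colon E^{**}\to\R^\N$ by
$\iota u=(\langle f_i,u\rangle)_{i\in\N}$. On each closed ball, with
the weak$^*$-topology, $\iota$ is a homeomorphism onto its image.
Consequently $P=\iota[E^{**}]$ is $\sigma$-compact, and
$\Theta\circ\iota^{-1}\colon P\to\R^\N$ is a Borel mapping with
range~$Z$. The additive group of~$E$ is Polish in the norm topology,
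and it acts continuously on~$\R^\N$ by $(x,\xi)\mapsto\iota x+\xi$.
The set~$P$ is invariant, and the orbits in~$P$ are precisely the
non-empty fibres of $\Theta\circ\iota^{-1}$. By~(T3), some Borel subset
of~$P$ is mapped bijectively onto~$Z$ by $\Theta\circ\iota^{-1}$, and
so~$Z$ is Borel by~(T4).
\end{proof}

\begin{proof}[Proof of Theorem~{\normalfont\ref{mainThm}}]
It is trivial that (b) implies~(a), and (a) implies~(c) by
Proposition~\ref{propBorel}.

\smallskip
(c)$\Rightarrow$(d). Suppose that~$Z_\A$ is Borel. Then so is
$\mathscr R=\{b\subseteq\N:1_b\in Z_\A\}$. For $b\in\mathscr R$, the
element~$q1_b$ of~$c_0(\A)$ takes only the values~$0$ and~$1$. Since
$\ker q=c_0$, it follows that~$\mathscr R$ consists of the sets which
differ in finitely many places from a finite, possibly empty, union of
members of~$\A$. In particular, the Borel set
\[ \{(b,c)\in\mathscr R\times\mathscr R : c\subseteq b,\
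\text{and both $c$ and $b\setminus c$ are infinite}\} \]
has countable vertical sections, so its projection onto the first
factor is Borel by~(T4). Removing this projection and the finite sets
from~$\mathscr R$, we see that
\[ \A'=\{a\mathbin{\triangle}f : a\in\A,\ f\subseteq\N\ \text{finite}\} \]
is Borel. Give~$\A'$ a finer Polish topology with the same Borel sets,
and let $(U_n)_{n\in\N}$ be a base for it.

For $b\in\A'$, almost disjointness implies that
\[ [b]:=\{b\mathbin{\triangle}f : f\subseteq\N\ \text{finite}\}
=\{c\in\A' : b\cap c\ \text{is infinite}\}. \]
Thus~$[b]$ is a non-empty, countable $G_\delta$-subset of~$\A'$, and
so it has an isolated point by Baire's theorem. Let~$n(b)$ be the
least~$n$ for which $U_n\cap[b]$ is a singleton. This number depends
only on~$[b]$, and it is a Borel function of~$b$ because there are
only countably many finite sets~$f$. Hence
$\B=\{b\in\A':b\in U_{n(b)}\}$ is a Borel set which contains exactly
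one member of~$[a]$ for each $a\in\A$. This proves~(d).

\smallskip
(d)$\Rightarrow$(b). Finite alterations do not affect~$Z_\A$, so we
may suppose that~$\A$ is Borel. By~(T4), there are a closed set
$\Omega\subseteq\N^\N$ and a continuous bijection
$h\colon\Omega\to\A$.

Let~$J$ be the James space, consisting of those $x\in c_0$ for which
\[ \|x\|_J^2=\sup\biggl\{\sum_{j=1}^n(x_{p_j}-x_{p_{j+1}})^2+x_{p_{n+1}}^2
: n\in\N,\ p_1<\cdots<p_{n+1}\biggr\}<\infty. \]
Its dual is separable, and $J^{**}=J\oplus\R\Phi$, where~$\Phi$ is the
weak$^*$-limit of the unit vectors $\sigma_m=e_1+\cdots+e_m$; see
\cite{james1} or \cite[Section~2]{LS}. The space
$Y=\bigl(\bigoplus_{t\in\N}J\bigr)_{c_0}$ has separable dual, and
$Y^{**}=\bigl(\bigoplus_{t\in\N}J^{**}\bigr)_{\ell_\infty}$. On bounded
subsets of~$Y^{**}$, the weak$^*$-topology is metrizable and coincides
with that of coordinatewise weak$^*$-convergence. Set
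\[ Y_1=\Bigl(\bigoplus_{t\in\N}J^{**}\Bigr)_{c_0}\subseteq Y^{**}, \]
and let $w_t\in Y_1$ have~$\Phi$ in coordinate~$t$ and zeros
elsewhere, so that $Y+\spa\{w_t:t\in\N\}$ is dense in~$Y_1$. For
$s=(s_j)_{j\in\N}\in\Omega$, define $v_s\in2B_{Y^{**}}$ by
\begin{equation}\label{eqv}
v_s(t)=\begin{cases}\Phi-\sigma_{s_1+\cdots+s_t}&\text{if}\ t\in h(s),\\
0&\text{otherwise.}\end{cases}
\end{equation}
Let~$L$ be the weak$^*$-closure of
$\{v_s:s\in\Omega\}\cup\{w_t:t\in\N\}$, let~$K$ be the weak$^*$-closed
absolutely convex hull of~$L$, and let~$M$ be the norm-closure of
$Y_1+\spa\{v_s:s\in\Omega\}$.

We claim that each element of~$L$ either has finite support or is
equal to~$v_s$ for some $s\in\Omega$. Since $(w_t)$ is weak$^*$-null,
it suffices to consider the weak$^*$-limit~$u$ of a sequence
$(v_{s^k})_{k\in\N}$. We may suppose that $(s^k)$ converges to some~$s$
in the compact space $(\N\cup\{\infty\})^\N$. If $s\in\N^\N$, then
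$s\in\Omega$, and the continuity of~$h$ implies that, for each~$t$, we
have $v_{s^k}(t)=v_s(t)$ eventually; thus $u=v_s$. Otherwise
$s_j=\infty$ for some~$j$. As $\Phi-\sigma_m\to0$ in the
weak$^*$-topology, \eqref{eqv} then shows that $u(t)=0$ for each
$t\ge j$. This proves the claim. Because~$h$ is injective, it follows
that the supports of any two distinct elements of~$L$ have finite
intersection.

Next we show that $K\subseteq M$. Let $\mu\in C(L)^*$. The barycentre
of the atomic part of~$\mu$ is the sum of a norm-convergent series of
multiples of elements of $L\subseteq M$, so we may suppose that~$\mu$
has no atoms. Set $\nu=|\mu|$, and consider the relatively open sets
$L_t=\{u\in L:u(t)\ne0\}$. The diagonal of $L\times L$ is
$(\nu\times\nu)$-null, and each point off the diagonal belongs to
$L_t\times L_t$ for only finitely many~$t$. By dominated convergence,
\[ \|r(\mu)(t)\|^2\le4\,\nu(L_t)^2=4\,(\nu\times\nu)(L_t\times L_t)\to0
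\quad\text{as}\ t\to\infty. \]
Thus $r(\mu)\in Y_1\subseteq M$, as required.

Consequently~$M$ is the norm-closure of $Y+\spa K$, so that
$\clspa\pi_Y[K]=M/Y$. By Proposition~\ref{propReal}, it only remains
to prove that $M/Y\cong Z_\A$.

Let $\Lambda\colon Y^{**}\to\ell_\infty$ be the operator determined by
$u(t)-(\Lambda u)_t\Phi\in J$ for each $t\in\N$. It vanishes on~$Y$,
maps~$Y_1$ onto~$c_0$, and satisfies $\Lambda v_s=1_{h(s)}$. Hence it
induces an operator $M/Y\to Z_\A$ with dense range, and it suffices to
show that
\begin{equation}\label{eqbelow}
\dist(u,Y)\le2\|\Lambda u\|
\end{equation}
whenever $u=y+\sum_{i=1}^k\lambda_iv_{s^i}$, where $y\in Y_1$,
$\lambda_1,\ldots,\lambda_k\in\R$, and $s^1,\ldots,s^k\in\Omega$ are
distinct. Set $z=\Lambda u$. The sets $h(s^1),\ldots,h(s^k)$ are
infinite and have finite pairwise intersections. Therefore~$z$
converges to~$\lambda_i$ along~$h(s^i)$, and
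\[ \limsup_{t\to\infty}\|u(t)\|\le2\max_{i\le k}|\lambda_i|\le2\|z\|. \]
For $n\in\N$, replacing $u(t)$ with $z_t\Phi$ for each $t\le n$
changes~$u$ by an element of~$Y$, so that
\[ \dist(u,Y)\le\max\Bigl\{\|z\|,\ \sup_{t>n}\|u(t)\|\Bigr\}. \]
Letting $n\to\infty$, we obtain~\eqref{eqbelow}.
\end{proof}

\begin{proof}[Proof of Corollary~{\normalfont\ref{mainCor}}]
Identify~$\N$ with the set of finite sequences of zeros and ones. For
$\alpha\in\{0,1\}^\N$, let $a_\alpha=\{\alpha|n:n\in\N\}$ be the set
of its initial segments; these sets are almost disjoint. Choose a set
$A\subseteq\{0,1\}^\N$ of cardinality~$\aleph_1$ which contains no
copy of the Cantor set, for instance a subset of a Bernstein set, and
let $\A=\{a_\alpha:\alpha\in A\}$. Then~$Z_\A$ has
density~$\aleph_1$.

Suppose that a closed subspace~$Z$ of~$Z_\A$ is isomorphic to
$X^{**}/X$ for some~$X$. By Proposition~\ref{propBorel}, $Z$ is Borel,
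so the set
\[ A_Z=\Bigl\{\alpha\in\{0,1\}^\N :
\limsup_{n\to\infty}|z_{\alpha|n}|>0\ \text{for some}\ z\in Z\Bigr\} \]
is analytic. It is contained in~$A$ because every element of~$Z_\A$
tends to zero along~$a_\alpha$ when $\alpha\notin A$. Hence~$A_Z$ is
countable by~(T4). Thus~$q[Z]$ is separable, and since
$\ker q=c_0$, so is~$Z$.
\end{proof}

\begin{note}
Theorem~\ref{mainThm} also holds for complex scalars. The implication
(d)$\Rightarrow$(b) follows by complexification. For
(a)$\Rightarrow$(c), observe that forming $X^{**}/X$ commutes with
restricting the scalars to~$\R$, and that the real space underlying
the complex version of~$Z_\A$ is $Z_\A\oplus Z_\A$. This is the real
space associated with two copies of~$\A$ on disjoint copies of~$\N$,
so Proposition~\ref{propBorel} applies to it.
\end{note}

\end{document}
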